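\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}

\title{Distance from the disc of the optimal domains\\ for high Dirichlet eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the solutions $\Om_k^*$ of the problem
$$\min\big\{\lambda_k(\Om)\;:\;\Om\subset\R^2\ \text{convex},\ |\Om|=1\big\},$$
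which are expected to approach a disc as $k\to\infty$. We prove that this cannot happen at any polynomial rate: for every large $k$, the isoperimetric deficit of $\Om_k^*$ and its distance from every disc of unit area are at least $(\log k)^{-C}$. The optimal value is at most $4\pi\big(k+\sqrt k-\sqrt k\,(\log k)^{-25}\big)$, so the two-term formula suggested by Weyl's law admits no power saving in the remainder. The bound on the deficit holds also for the minimizers without the convexity constraint. Under a perimeter constraint, on the contrary, we obtain a power saving and a polynomial rate.
\end{abstract}

\section{Introduction}
This paper concerns the behaviour, for large $k$, of the shape optimization problems
\begin{align}
\lambda_k^*&=\min\big\{\lambda_k(\Om)\,:\,\Om\subset\R^2\ \text{open and convex},\ |\Om|=1\big\},\label{pbconv}\\
&\phantom{{}={}}\min\big\{\lambda_k(\Om)\,:\,\Om\subset\R^2\ \text{quasi-open},\ |\Om|=1\big\},\label{pbfree}
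\end{align}
where $\lambda_k(\Om)$ is the $k^{th}$ eigenvalue of the Dirichlet Laplacian. Both problems have solutions (see \cite{henrot} for the first and \cite{bucur,mp} for the second), and these have finite perimeter \cite{bucur}.

By the two-term Weyl law, the first term in the expansion of $\lambda_k(\Om)$ depends on the area only, and the second is proportional to the perimeter. For the disc $B$ of unit area one has (see \cite{kf,cdv})
\begin{equation}\label{disc}
\lambda_k(B)=4\pi\big(k+\sqrt k\big)+O(k^{1/3}).
\end{equation}
This leads to the well-known conjecture that the optimal sets converge to a disc as $k\to\infty$, and with it to a quantitative question. Does the optimal value satisfy \eqref{disc} with some remainder $O(k^{1/2-\eps})$, and are the optimal sets within $O(k^{-\eps})$ of a disc?

Convergence to the isoperimetric set has been proved for several related problems: by Antunes and Freitas for rectangles \cite{af}, by Bucur and Freitas under a perimeter constraint \cite{bf}, and by Frank and Larson for Riesz means on convex sets \cite{fl}. For \eqref{pbfree}, already the first term of the expansion is equivalent to P\'olya's conjecture \cite{ces}, which Tang and Wang have recently proved for simply connected domains \cite{tw}. In the other direction, Berger showed that the disc itself does not solve \eqref{pbfree} for any $k>3$ \cite{berger}. We know of no published upper bound for $\lambda_k^*$ that improves on \eqref{disc} by more than its error term.

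The heuristic argument ignores the oscillating part of the spectrum, which is governed by the periodic billiard trajectories. For a fixed domain this part is usually of lower order. In \eqref{pbconv}, however, the domain can be adapted to $k$, and we show that the answer to the quantitative question is negative. The main results are Theorem \ref{thvalue} and Theorem \ref{thmain}. They state that, for every large $k$,
\begin{equation}\label{res1}
\lambda_k^*\le4\pi\Big(k+\sqrt k-\frac{\sqrt k}{(\log k)^{25}}\Big),
\end{equation}
and that every solution $\Om_k^*$ of \eqref{pbconv} satisfies
\begin{equation}\label{res2}
P(\Om_k^*)-P(B)\ge(\log k)^{-C},\qquad \inf_{x\in\R^2}|\Om_k^*\,\triangle\,(x+B)|\ge(\log k)^{-C},
\end{equation}
where $P$ is the perimeter. The first inequality in \eqref{res2} holds for the solutions of \eqref{pbfree} too. We do not decide whether the optimal sets converge to the disc. If they do, by \eqref{res2} the convergence is at best logarithmic.

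To prove \eqref{res1} we fix a large integer $q$ and build a convex set bounded by many equal arcs, of length about $\ell=\pi q^{-11}$. Two opposite arcs form a resonator, in which the rays close up after $q$ reflections with an error of order $q^{-q}$. These rays produce clusters of eigenvalues. In units of $\sqrt k$, the clusters lower the eigenvalue by at least $c\,\ell^2q^{-3}$, while the additional perimeter costs only $C\ell^2q^{-4}$. The profile of the arcs is a truncation, at a rational rotation number, of Treschev's formally linearizable billiard \cite{treschev} (see also \cite{wz}). The link between periodic rays and clusters is classical \cite{dg}. The closest earlier result is that of Lazutkin and Terman \cite{lt}, who showed that no power saving in the two-term Weyl law holds for all smooth convex domains. Here the deviation from Weyl's law must in addition have the right sign, exceed the isoperimetric deficit, and occur at a prescribed index.

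To pass from \eqref{res1} to \eqref{res2} we prove a two-term upper bound for the counting function, with a power saving, that is uniform over all planar sets of small isoperimetric deficit (Theorem \ref{thjordan} and Corollary \ref{corgeneral}). It starts from the boundary monodromy of Tang and Wang, in the form given by Baur \cite{baur}.

\medskip
Section \ref{prel} collects notation and the results we quote. The competitors are constructed in Section \ref{billiard}, and Section \ref{clusters} deduces \eqref{res1}. Section \ref{weyl} contains the uniform bound for the counting function. In Section \ref{optimal} we prove \eqref{res2} and treat the perimeter constraint.

\section{Preliminary results}\label{prel}
Our conventions are the following.
\begin{itemize}
\item We identify $\R^2$ with $\mathbb C$. The letters $C$ and $c$ stand for positive absolute constants, whose values may vary.
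\item In Sections \ref{billiard} and \ref{clusters}, $q$ is a large even integer, and $X\lessapprox Y$ means $X\le C^qY$.
\item $\delta(\Om)=P(\Om)^2/(4\pi|\Om|)-1$ is the isoperimetric deficit.
\item For $\ka>0$ we set
$$N_\Om(\ka)=\#\{j:\lambda_j(\Om)\le\ka^2\},\qquad W_\Om(\ka)=\frac{|\Om|\ka^2}{4\pi},\qquad E_\Om=N_\Om-W_\Om+\sqrt{W_\Om}.$$
Thus $E_\Om$ is the excess of the counting function over the two-term Weyl law of the disc with the same area. The numbers $\sqrt{\lambda_j(\Om)}$ are called \emph{frequencies}.
\end{itemize}

\subsection{Eigenvalues and counting functions}
For a measurable set $\Om$ of finite measure, we define $\lambda_j(\Om)$ by the min-max formula over the functions in $H^1(\R^2)$ that vanish a.e.\ outside $\Om$. These are the usual eigenvalues if $\Om$ is a Lipschitz open set. For a quasi-open set they do not exceed the usual ones, so upper bounds for $N_\Om$ apply to both notions. If $\Om_1,\dots,\Om_n$ are disjoint subsets of $\Om$, then
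\begin{equation}\label{bracket}
N_\Om\ge N_{\Om_1}+\dots+N_{\Om_n}.
\end{equation}
The next estimate goes back to Courant \cite{courant}.

\begin{lemma}\label{courant}
If $G$ is bounded by a Jordan curve of length $P$, then $N_G(\ka)\ge W_G(\ka)-C\ka P\log(2+\ka P)$.
\end{lemma}
\begin{proof}
By scaling let $\ka=1$. We may assume $P\ge1$, since $|G|\le P^2$. Consider the maximal dyadic squares contained in $G$ that have side $s\ge1$. Those of side $s$ lie within distance $3s$ of $\partial G$, and $s\le P$, so there are at most $CP/s$ of them. Each has at least $s^2/(4\pi)-Cs$ eigenvalues in $[0,1]$. Up to a null set, the rest of $G$ lies within distance $2$ of $\partial G$, and so has area at most $CP$. We conclude by \eqref{bracket}.
\end{proof}

\subsection{Two results on Weyl's law}
The first result is the planar case of \cite[Theorem 1.2]{fl}.

\begin{teo}[Frank--Larson]\label{thfl}
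If $\Om\subset\R^2$ is open, bounded and convex, with inradius $r$, then for every $\ka>0$
$$\Big|\int_0^\ka\Big(N_\Om(s)-W_\Om(s)+\frac{P(\Om)}{4\pi}\,s\Big)s\,ds\Big|\le CP(\Om)\,\ka^3\,(r\ka)^{-1/11}.$$
\end{teo}

The second is used only from Section \ref{weyl} on. Let $S$ be the shift $Se_n=e_{n+1}$ on $\ell^2(\{1,2,\dots\})$. Let $\Om$ be a Lipschitz Jordan domain, and let $\gamma:[0,2\pi]\to\mathbb C$ be a positively oriented Lipschitz parametrization of $\partial\Om$, extended periodically. Define unitary operators $U(t)$ by
\begin{equation}\label{transport}
U'=-\frac{i\ka}2\big(\gamma'S^*+\overline{\gamma'}S\big)U,\qquad U(0)=I,\qquad V:=U(2\pi).
\end{equation}
The monodromy $V$ was introduced in \cite{tw}. The following statement is contained in \cite[Theorem 1.1]{baur}.

\begin{teo}[Tang--Wang, Baur]\label{thbaur}
Write $V^*=e^{i\Theta}$, where $\Theta$ is self-adjoint with eigenvalues in $[0,2\pi)$. Then $\Theta$ is of trace class and
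$$N_\Om(\ka)=W_\Om(\ka)-\frac1{2\pi}\tr\Theta.$$
In particular $N_\Om\le W_\Om$.
\end{teo}

\subsection{Billiard trajectories and Jacobi fields}
A \emph{Jacobi field} along a billiard trajectory of unit speed is a continuous function $Y(t)$, affine between reflections, whose derivative jumps at each reflection according to the mirror equation
\begin{equation}\label{mirror}
\dot Y^+-\dot Y^-=-\frac{2H}{\cos\iota}\,Y.
\end{equation}
Here $H$ is the curvature of the boundary and $\iota$ is the angle between the ray and the normal. The real Jacobi fields are the transversal components of the infinitesimal variations of the trajectory, the transversal unit vector being reflected together with the ray (see \cite{tab}). For a complex Jacobi field, $\mathrm{Im}(\overline Y\dot Y)$ is constant.

\section{Convex sets with almost periodic trajectories}\label{billiard}
We set
$$\alpha=\frac{2\pi}q,\qquad\beta=\sin^2\frac\pi q,\qquad a_0=q^{-9},\qquad\ell=\pi q^{-11},\qquad\eps=q^{-q}.$$
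Given an even polynomial $h$ with $h(0)=0$, let $p(\theta)=(1+h(\theta))e^{i\theta}$. We look at the billiard between the two arcs $\pm p(\theta)$, for small $\theta$. The points $(-1)^{j+1}p(\theta_j)$ are the consecutive vertices of a trajectory if and only if $\mathcal E(\theta_{j-1},\theta_j,\theta_{j+1})=0$ for all $j$, where
$$\mathcal E(\theta^-,\theta,\theta^+)=\partial_\theta\big[L(\theta,\theta^-)+L(\theta,\theta^+)\big],\qquad L(\theta,\theta')=|p(\theta)+p(\theta')|.$$
With $\varrho=1+h(\theta)$ and $\tilde\varrho=1+h(\theta')$ we have
$$\partial_\theta L=\frac{h'(\theta)\big(\varrho+\tilde\varrho\cos(\theta-\theta')\big)-\varrho\tilde\varrho\sin(\theta-\theta')}{\big(\varrho^2+\tilde\varrho^2+2\varrho\tilde\varrho\cos(\theta-\theta')\big)^{1/2}}.$$
Therefore
\begin{equation}\label{expE}
\mathcal E=\tfrac12(\theta^++\theta^-)-\theta+2h'(\theta)+\mathcal G\big(\theta,\theta^\pm,h(\theta),h(\theta^\pm),h'(\theta)\big),
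\end{equation}
where $\mathcal G$ is a convergent power series in seven variables, independent of $h$ and $q$, with no constant or linear terms.

\begin{lemma}\label{profile}
For $q$ large there exist $h$ and $\Phi$ of the form
$$h'(\theta)=\beta\theta+\sum_nc_n\theta^n,\qquad\Phi(a,\psi)=a\cos\psi+\sum_na^n\phi_n(\psi),$$
where $n$ runs over the odd integers in $[3,q-3]$ and the $\phi_n$ are real trigonometric polynomials, such that
\begin{equation}\label{major}
\sum_n\big(\|\phi_n\|+|c_n|\big)a_0^n\le q^{-5}a_0
\end{equation}
and, for $0\le a\le\ell$ and every $\psi$,
\begin{equation}\label{residual}
\big|\mathcal E\big(\Phi(a,\psi-\alpha),\Phi(a,\psi),\Phi(a,\psi+\alpha)\big)\big|\le\eps.
\end{equation}
Here $\|\cdot\|$ is the sum of the moduli of the Fourier coefficients.
\end{lemma}
\begin{proof}
\emph{Step 1. The recursion.} We look for $\phi_n$ in the span $\mathcal T_n$ of the functions $\cos j\psi$, with $j\le n$ odd, and we expand the function in \eqref{residual} in powers of $a$. Since $\mathcal E$ is odd, and symmetric in $\theta^\pm$, the coefficient of $a^n$ vanishes for even $n$ and belongs to $\mathcal T_n$ for odd $n$. For $n=1$ it vanishes because $1-2\beta=\cos\alpha$. For odd $n\ge3$ it equals
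$$\mathcal L\phi_n+2c_n\cos^n\psi+r_n,\qquad\text{where}\quad\mathcal L\cos j\psi=(\cos j\alpha-\cos\alpha)\cos j\psi,$$
and $r_n$ is the coefficient of $a^n$ in
\begin{equation}\label{nonlin}
2\sum_ic_i\big(\Phi^i-(a\cos\psi)^i\big)+\mathcal G.
\end{equation}
The term $r_n$ depends only on the $\phi_i$ and $c_i$ with $i\le n-2$.

The cosine coefficients of $\cos^n\psi$ are non-negative and add up to $1$. That of $\cos\psi$ is the largest, so it is at least $1/q$. We choose $c_n$ so that $2c_n\cos^n\psi+r_n$ has no component along $\cos\psi$; then $2|c_n|\le q\|r_n\|$. For $3\le j\le q-3$ we have $\cos\alpha-\cos j\alpha\ge\cos\alpha-\cos3\alpha\ge q^{-2}$. Hence we can choose $\phi_n$ so as to cancel the other components, and
\begin{equation}\label{step}
\|\phi_n\|+|c_n|\le2q^3\|r_n\|.
\end{equation}

\emph{Step 2. The estimates.} Give a series $\sum a^if_i(\psi)$ the norm $\sum a_0^i\|f_i\|$. This norm is submultiplicative and invariant under translations in $\psi$. Let $x_1=0$ and $x_n=\sum_{3\le i\le n}(\|\phi_i\|+|c_i|)a_0^{i-1}$, and assume $x:=x_{n-2}\le q^{-5}$. Form \eqref{nonlin} using only the coefficients of index at most $n-2$. The first term has norm at most
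$$2a_0x\big((1+x)^q-1\big)\le4qa_0x^2.$$
The seven arguments of $\mathcal G$ have norm at most $Ca_0$, so the second term has norm at most $Ca_0^2$. By \eqref{step},
$$x_n\le8q^4x^2+Cq^3a_0\le Cq^{-6}\le q^{-5},$$
and \eqref{major} follows by induction. In the same way, the function in \eqref{residual} has norm at most $Ca_0\le1$. Its expansion starts at order $q-1$. For $a\le\ell$ it is therefore bounded by $(\pi q^{-2})^{q-1}\le\eps$.
\end{proof}

By \eqref{major}, on the interval $|\theta|\le10\ell$ we have $\beta/2\le h''\le2\beta$, and the first four derivatives of $h$ are bounded by $q^C$. Let $\varrho$ be the $2\ell$-periodic function equal to $1+h$ on $[-\ell,\ell]$, and define
$$\Om_q=\{re^{i\theta}:0\le r<\varrho(\theta)\}.$$
This set contains the unit disc and is bounded by an even number $q^{11}$ of congruent arcs, with curvature $1+O(\beta)$. At the corners $\varrho'$ jumps downwards, so $\Om_q$ is convex. Since $\varrho\ge1$ and $|\varrho'|\le2\beta\ell$, the Cauchy--Schwarz inequality gives
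\begin{equation}\label{cost}
P(\Om_q)\le\int_0^{2\pi}\Big(\varrho+\frac{\varrho'^2}2\Big)d\theta\le\sqrt{4\pi|\Om_q|}+C\ell^2q^{-4}.
\end{equation}
Let $\mathcal I$ be the set of initial positions and directions $(x,e^{i\varphi})$ such that
$$x=(s+iy)e^{i\varphi},\qquad|s|\le\frac12,\qquad|y|\le\frac\ell{20q},\qquad\dist(\varphi,2\ell\Z)\le\frac\ell{20}.$$
Its measure with respect to $dx\,d\varphi$ is
\begin{equation}\label{measI}
|\mathcal I|=\frac{\pi\ell}{100q}.
\end{equation}

\begin{prop}\label{return}
Let $x(t)$ be a billiard trajectory of unit speed in $\Om_q$, with initial data in $\mathcal I$. In the time interval $[0,2q]$ it has exactly $q$ reflections. They take place on two opposite arcs, at distance at least $\ell/4$ from the corners, with $\iota=O(\ell)$. Moreover,
$$|x(2q)-x(0)|+|\dot x(2q)-\dot x(0)|\lessapprox\eps,$$
and every Jacobi field with $|Y(0)|+|\dot Y(0)|\le2$ satisfies
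$$|Y(2q)-Y(0)|+|\dot Y(2q)-\dot Y(0)|\lessapprox\sqrt\eps.$$
\end{prop}
\begin{proof}
Since $\partial_{\theta^+}\mathcal E$ is close to $1/2$, the equation $\mathcal E=0$ defines the billiard map $\mathcal B:(\theta^-,\theta)\mapsto(\theta,\theta^+)$ on $[-\ell,\ell]^2$. Its first derivatives are bounded by $C$ and its second derivatives by $q^C$.

Let $M$ be the linear map $ae^{i\psi}\mapsto(a\cos\psi,a\cos(\psi+\alpha))$. Its inverse satisfies
\begin{equation}\label{Minv}
|M^{-1}(\theta_0,\theta_1)|\le2|\theta_0|+\tfrac q6|\theta_1-\theta_0|.
\end{equation}
By \eqref{major}, the map $ae^{i\psi}\mapsto(\Phi(a,\psi),\Phi(a,\psi+\alpha))$ differs from $M$ by at most $2q^{-5}a$. By \eqref{Minv} and Brouwer's theorem, its image of $\{a\le\ell/2\}$ contains $M\{a\le\ell/3\}$.

Take $(\theta_0,\theta_1)\in M\{a\le\ell/3\}$, choose a corresponding $(a,\psi)$, and set $\bar\theta_j=\Phi(a,\psi+j\alpha)$. This sequence is $q$-periodic, and by \eqref{residual} it obeys the reflection law up to $\eps$. By induction, the true orbit satisfies $|\theta_j-\bar\theta_j|\le C^j\eps$ for $j\le q+1$. In particular $|\theta_j|\le0.6\,\ell$, and
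$$|\mathcal B^q-\mathrm{id}|\lessapprox\eps,\qquad|D^2\mathcal B^q|\lessapprox1\qquad\text{on }M\{a\le\ell/3\}.$$
Taylor's formula, with increments of length $\sqrt\eps$, then gives $|D\mathcal B^q-I|\lessapprox\sqrt\eps$ on $M\{a\le\ell/4\}$.

The length $\sum_{j=0}^{q-1}L(\bar\theta_j,\bar\theta_{j+1})$ equals $2q$ for $a=0$. By periodicity, its derivative in $a$ is $\sum_j\mathcal E(\bar\theta_{j-1},\bar\theta_j,\bar\theta_{j+1})\,\partial_a\bar\theta_j=O(q\eps)$. Hence the first $q$ chords of the true orbit have total length $2q+O(C^q\eps)$.

Now consider initial data in $\mathcal I$. By symmetry we may assume $|\varphi|\le\ell/20$. The chord through $x$ has $|\theta_0-\varphi|,|\theta_1-\varphi|\le2|y|$, so $(\theta_0,\theta_1)\in M\{a\le\ell/4\}$ by \eqref{Minv}. The assertions on $x(t)$ follow. Finally, $(Y,\dot Y)$ at a point of a chord is obtained from the variations of the two endpoints by a matrix that is uniformly invertible and depends in a Lipschitz way on the chord and on the point. As $q$ is even, the transversal vector returns with its initial orientation. The estimate for $Y$ therefore follows from the one for $D\mathcal B^q$.
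\end{proof}

\section{Clusters of eigenvalues}\label{clusters}
Fix a large integer $k$. Let $q$ be the least even integer with $q^q\ge k^3$, and let $\Om=\Om_q$. Define $K$ and $K_1$ by
$$K_1=K^{21/22},\qquad W_\Om(K+K_1)=k.$$
As $k\to\infty$ we have $q\to\infty$ and
\begin{equation}\label{scales}
K\sim2\sqrt k,\qquad q=o(\log k),\qquad C^q=K^{o(1)},\qquad\eps\le K^{-4}.
\end{equation}
Let $A$ be the square root of the Dirichlet Laplacian of $\Om$. For $x_0,\xi\in\R^2$ we use the coherent states
$$g_{x_0,\xi}(x)=\sqrt{K/\pi}\;\exp\big(i\xi\cdot(x-x_0)-K|x-x_0|^2/2\big),$$
restricted to $\Om$ when necessary. The proof of the next lemma uses Gaussian beams of the lowest order (see \cite{ralston}). We give the details because the number of reflections is unbounded.

\begin{lemma}\label{beam}
Let $(x_0,\omega)\in\mathcal I$, $\ka\in[K,2K]$ and $g=g_{x_0,\ka\omega}$. Set
$$\Sigma_\ka=\Big\{s:\ |s-\ka|\le K^{2/3},\ \dist\Big(s,\frac\pi{2q}\Z\Big)<K^{-1/4}\Big\}.$$
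If $k$ is large, then $\|1_{\Sigma_\ka}(A)g\|_{L^2(\Om)}^2\ge1/2$.
\end{lemma}
\begin{proof}
We call a quantity \emph{negligible} if it decays faster than every power of $K$.

\emph{Step 1. An approximate wave.} Let $t_1<\dots<t_q$ be the reflection times of the trajectory issued from $(x_0,\omega)$. Let $Y$ be the Jacobi field with $Y(0)=1$ and $\dot Y(0)=iK/\ka$. For $0\le j\le q$, let $x_j(t)$ and $Y_j(t)$ be the affine functions that coincide with $x(t)$ and $Y(t)$ after exactly $j$ reflections. By \eqref{mirror} and the identity $\mathrm{Im}(\overline Y_j\dot Y_j)=K/\ka$, we have
$$|Y_j|+|\dot Y_j|+|Y_j|^{-1}\lessapprox1\qquad\text{on }[0,2q].$$
Denote by $s$ and $y$ the components of $x-x_j(t)$ along $\dot x_j$ and across it, and put
$$v_j=(-1)^j\sqrt{K/\pi}\;e^{i\ka s-Ks^2/2}\,b_j(t,y),\qquad b_j=Y_j^{-1/2}\exp\Big(\frac{i\ka\dot Y_j}{2Y_j}\,y^2\Big),\qquad v=\sum_{j=0}^qv_j.$$
The square root is continued along the trajectory, starting from the value $1$. Then
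$$|v_j|=\sqrt{K/\pi}\,|Y_j|^{-1/2}\exp\Big(-\frac K2\big(s^2+|Y_j|^{-2}y^2\big)\Big),$$
so $v_j$ and its derivatives are negligible where $|x-x_j(t)|\ge K^{-1/3}$. Since $2i\ka\,\partial_tb_j+\partial_y^2b_j=0$, we get
$$(\partial_t^2-\Delta)v_j=(-1)^j\sqrt{K/\pi}\;e^{i\ka s-Ks^2/2}\big(2Ks\,\partial_tb_j+\partial_t^2b_j\big).$$
It follows that, for $0\le t\le2q$,
\begin{equation}\label{interior}
\|(\partial_t^2-\Delta)v\|_{L^2(\Om)}+\|\partial_tv+i\ka v\|_{L^2(\Om)}\lessapprox K^{1/2}.
\end{equation}
In $\Om$, all terms except $v_0$ are negligible at $t=0$, and all except $v_q$ at $t=2q$. By Proposition \ref{return} and \eqref{scales}, for one choice of the sign,
\begin{equation}\label{ends}
\|v(0)-g\|_{L^2(\Om)}+\|v(2q)\mp g\|_{L^2(\Om)}\lessapprox K^{-1/2}.
\end{equation}

\emph{Step 2. The boundary values.} On $[0,2q]\times\partial\Om$ the function $v$ is negligible, except within distance $CK^{-1/3}$ of one of the points $(t_j,x(t_j))$. There the boundary is smooth, and only $v_{j-1}+v_j$ matters. Let $\tau$ be the arc length measured from $x(t_j)$, and let $r=|\tau|+|t-t_j|$. On the boundary, the coordinates of the incoming $(-)$ and of the outgoing $(+)$ beam are
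$$s^\pm=\tau\sin\iota-(t-t_j)\pm\tfrac12H\tau^2\cos\iota+O(C^qr^3),\qquad(y^\pm)^2=\tau^2\cos^2\iota+O(C^qr^3).$$
The difference of the two exponents is therefore
$$i\ka\tau^2\Big(H\cos\iota+\frac{\dot Y^+-\dot Y^-}{2Y(t_j)}\cos^2\iota\Big)+O(C^qKr^3),$$
and the first term vanishes by \eqref{mirror}. The factors $(-1)^{j-1}Y_{j-1}^{-1/2}$ and $(-1)^jY_j^{-1/2}$ are opposite at $t=t_j$. Hence
$$|v_{j-1}+v_j|\lessapprox K^{1/2}(r+Kr^3)\exp(-C^{-q}Kr^2),$$
and after integration
\begin{equation}\label{boundary}
\|v\|_{L^2([0,2q]\times\partial\Om)}\lessapprox K^{-1/2}.
\end{equation}

\emph{Step 3. Comparison with exact waves.} Let $\Pi=1_{[K/2,3K]}(A)$, and take $f=\Pi f$ with $\|f\|=1$. The wave $w=e^{-itA}f$ takes values in $H^2(\Om)\cap H^1_0(\Om)$, because $\Om$ is convex. Since $x\cdot\nu\ge1$ on $\partial\Om$, Rellich's multiplier $x\cdot\nabla\overline w$ gives
$$\int_0^{2q}\!\!\int_{\partial\Om}|\partial_\nu w|^2\le Cq\big(\|Af\|^2+\|\nabla f\|^2\big)\le CqK^2.$$
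By Green's formula,
$$\frac d{dt}\int_\Om\big(\partial_tv\,\overline w-v\,\partial_t\overline w\big)=\int_\Om\overline w\,(\partial_t^2-\Delta)v-\int_{\partial\Om}v\,\partial_\nu\overline w.$$
By \eqref{interior}, the integral on the left equals $-i\langle v,(\ka+A)w\rangle+O(C^qK^{1/2})$. We integrate over $[0,2q]$ and use \eqref{interior}, \eqref{ends} and \eqref{boundary} to get
$$\big|\big\langle g,(\ka+A)(\pm e^{-2iqA}-1)f\big\rangle\big|\lessapprox K^{1/2}.$$
As $f$ is arbitrary, $\|(\pm e^{2iqA}-1)\Pi g\|\lessapprox K^{-1/2}$. So the part of $\Pi g$ with frequencies at distance at least $K^{-1/4}$ from $\frac\pi{2q}\Z$ has norm $o(1)$.

Finally, let $\chi$ be a fixed smooth cut-off function, supported in the unit disc and equal to $1$ for $|x|\le3/4$. Then $g-\chi g$ is negligible and $\|(A^2-\ka^2)\chi g\|\le CK^{3/2}$. So the part of $g$ with frequencies outside $[\ka-K^{2/3},\ka+K^{2/3}]$ also has norm $o(1)$.
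\end{proof}

We now show that the clusters force a positive excess. Nothing needs to be known about the other billiard trajectories.

\begin{prop}\label{excess}
If $k$ is large, there is $\ka\in I:=[K,K+K_1]$ such that $E_\Om(\ka)\ge c\,q^{-25}K$.
\end{prop}
\begin{proof}
Let $s_1,\dots,s_n$ be the points of $\frac\pi{2q}\Z$ in $[K+1,K+K_1-1]$, so that $n\le qK_1$. Let $m_i$ be the number of frequencies in $(s_i-w,s_i+w)$, where $w=K^{-1/4}$. By Plancherel's theorem, every normalized eigenfunction $u$ satisfies
$$\iint|\langle u,g_{x_0,\xi}\rangle|^2\,dx_0\,d\xi=(2\pi)^2.$$
We sum over the eigenfunctions counted by the $m_i$, and we keep only the points $(x_0,\ka\omega)$ with $(x_0,\omega)\in\mathcal I$ and $\ka$ in the middle half of $I$. Lemma \ref{beam} and \eqref{measI} give, with an absolute constant $c_1>0$,
\begin{equation}\label{count}
\sum_im_i\ge c_1\frac\ell qKK_1.
\end{equation}

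Let $R(s)=N_\Om(s)-W_\Om(s)+P(\Om)s/(4\pi)$ and $R^*=\sup_IR$. Put $\tau=c_1\ell/(4q^2)$. Then $\tau\ge2w$, and the intervals $I_i=[s_i-w-\tau,s_i-w]\subset I$ are disjoint. Since $W_\Om'\le K$ on $I$, for $s\in I_i$ we have
$$R^*-R(s)\ge R(s_i+w)-R(s)\ge m_i-2K\tau.$$
As $R^*-R\ge0$ on all of $I$, \eqref{count} yields
$$\int_I(R^*-R)\,ds\ge\tau\Big(c_1\frac\ell qKK_1-2K\tau qK_1\Big)=\frac{c_1^2}8\,\frac{\ell^2}{q^3}\,KK_1.$$
On the other hand, $|\int_IR(s)s\,ds|\le CK^{3-1/11}$ by Theorem \ref{thfl}. Consequently,
$$R^*\ge c\,\ell^2q^{-3}K-CK^{1-1/22}.$$
By \eqref{cost}, $E_\Om\ge R-C\ell^2q^{-4}K$ on $I$. The constants are absolute and $q\to\infty$, so the claim follows from \eqref{scales}.
\end{proof}

It remains to reach the prescribed index without losing convexity.

\begin{teo}\label{thvalue}
For every sufficiently large $k$,
$$\lambda_k^*\le4\pi\big(k+\sqrt k-\gamma_k\big),\qquad\text{where}\quad\gamma_k=\frac{\sqrt k}{(\log k)^{25}}.$$
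\end{teo}
\begin{proof}
Let $\ka$ be given by Proposition \ref{excess}. Then $k-Ck^{1-1/44}\le W_\Om(\ka)\le k$.

For $t>0$, let $\Om^t$ be the interior of the convex hull of $\Om$ and the point $1+t$, and let $D_t=\Om^t\setminus\overline\Om$. For $t\le c\ell^2$, the set $D_t$ is a curvilinear triangle resting on a single arc of $\partial\Om$, whose curvature is close to $1$. Its area is therefore comparable to $t^{3/2}$ and its perimeter to $t^{1/2}$. Since $k^{-1/44}=o(\ell^3)$, there is $t$ in this range such that
$$W_{\Om^t}(\ka)=k+\sqrt k-\gamma_k,\qquad P(D_t)\le Ck^{-1/132}.$$
By \eqref{bracket}, Lemma \ref{courant} and Proposition \ref{excess},
\begin{align*}
N_{\Om^t}(\ka)&\ge W_\Om(\ka)-\sqrt{W_\Om(\ka)}+E_\Om(\ka)+W_{D_t}(\ka)-Ck^{1/2-1/132}\log k\\
&\ge k-\gamma_k+c\,q^{-25}\sqrt k-Ck^{1/2-1/132}\log k.
\end{align*}
Since $q=o(\log k)$, the last expression exceeds $k$. Hence $|\Om^t|\lambda_k(\Om^t)\le|\Om^t|\ka^2=4\pi W_{\Om^t}(\ka)$, and we rescale $\Om^t$ to unit area.
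\end{proof}

\section{Weyl's law for sets of small isoperimetric deficit}\label{weyl}
We now show that a set very close to the disc cannot have a large excess. In view of Theorem \ref{thbaur} we need a lower bound for $\tr\Theta$. Since $\Theta\ge0$, it is enough to prove that a suitable part of its spectrum is equidistributed.

A \emph{symbol} is a smooth function $\sigma(x,\vt)=\sum_j\sigma_j(x)e^{ij\vt}$ on $[0,\infty)\times(\R/2\pi\Z)$ that vanishes for $x\ge2$. We denote its $C^6$ norm by $|\sigma|_6$. For $\ka\ge1$ we quantize it as a Toeplitz-type matrix with a Hankel correction,
$$\Op(\sigma)_{nm}=\sigma_{n-m}(m/\ka)-\sigma_{n+m}(0),\qquad n,m\ge1.$$
We also set
$$\mathcal Ne_n=ne_n,\qquad J=\frac\ka2(S+S^*)-\mathcal N,\qquad\mathcal D=\partial_\vt-\sin\vt\,\partial_x.$$
We write $O_1(X)$ for an operator of trace norm at most $CX$. The following elementary calculus is proved in the Appendix.

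\begin{lemma}\label{calculus}
Let $\sigma$ and $\tau$ be symbols.
\begin{enumerate}[(a)]
\item $\Op(\sigma)$ is of trace class, $\|\Op(\sigma)\|\le C|\sigma|_6$, and $\tr\Op(\sigma)=\frac\ka{2\pi}\iint\sigma\,dx\,d\vt+O(|\sigma|_6)$.
\item $\Op(\sigma)\Op(\tau)=\Op(\sigma\tau)+O_1(|\sigma|_6|\tau|_6)$. The operators $\Op(\sigma)^*-\Op(\overline\sigma)$, $[S,\Op(\sigma)]$ and $[S^*,\Op(\sigma)]$ are $O_1(|\sigma|_6)$.
\item If $\sigma(0,\vt)$ is even in $\vt$, then $[J,\Op(\sigma)]=i\Op(\mathcal D\sigma)+O_1(|\sigma|_6)$.
\end{enumerate}
\end{lemma}

\begin{teo}\label{thjordan}
There are absolute constants $C,c>0$ such that, for every Lipschitz Jordan domain $\Om$ and every $\ka>0$,
$$E_\Om(\ka)\le C\sqrt W\,\big(\delta+W^{-1}\big)^c,\qquad\text{where }W=W_\Om(\ka),\ \delta=\delta(\Om).$$
\end{teo}
\begin{proof}
Since $N_\Om\le W$, we may assume that $\delta+W^{-1}$ is small. By scaling let $P(\Om)=2\pi$, so that $\sqrt W\le\ka/2\le2\sqrt W$.

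\emph{Step 1. The rotating frame.} Let $\gamma(t)=\sum\gamma_ne^{int}$ be the parametrization by arc length. As in Hurwitz's proof of the isoperimetric inequality,
$$\sum n^2|\gamma_n|^2=1,\qquad\sum n|\gamma_n|^2=\frac{|\Om|}\pi=\frac1{1+\delta},\qquad\text{hence}\qquad\sum_{n\ne1}n^2|\gamma_n|^2\le2\delta.$$
After a rotation of $\Om$ we thus have $\gamma'=e^{it}(1+\zeta(t))$, with $\int_0^{2\pi}|\zeta|\le C\sqrt\delta$. Let $Z(t)=e^{it\mathcal N}U(t)$, so that $Z(2\pi r)=V^r$ for every integer $r\ge0$. By \eqref{transport}, a smooth family of symbols $\sigma_t$ satisfies
\begin{equation}\label{heis}
\frac d{dt}\big(Z^*\Op(\sigma_t)Z\big)=Z^*\Big(\Op(\partial_t\sigma_t)+i\Big[J+\frac\ka2(\zeta S^*+\overline\zeta S),\Op(\sigma_t)\Big]\Big)Z.
\end{equation}

\emph{Step 2. The symbols.} On the region $\{0\le x<1+\cos\vt,\ |\vt|<\pi\}$, which has area $2\pi$, define
$$a=\arccos(\cos\vt-x),\qquad\nu=\pi/a.$$
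Then $\mathcal Da=0$ and $|\vt|\le a$, with equality when $x=0$. The image of $dx\,d\vt$ under $a$ is the measure $2a\sin a\,da$.

Let $\eta>0$ be small. Call $a\in(0,\pi)$ \emph{good} if $\eta\le a\le\pi-\eta$ and $|1-e^{2\pi ir\nu}|\ge\eta^2$ for all integers $1\le r\le1/\eta$. For each $r$, the set where $|1-e^{2\pi ir\nu}|\le2\eta^2$ has measure at most $C\eta^2$, because $|da|=\pi\nu^{-2}d\nu$ and $\nu>1$. Taking a product of cut-off functions, we find a smooth $\chi(a)$ with values in $[0,1]$, supported in the good set and equal to $1$ outside a set of measure $C\eta$, whose first six derivatives are bounded by $\eta^{-C}$. For $1\le r\le1/\eta$ and $0\le t\le2\pi r$ put
$$f=\sin\frac{\pi\chi(a)}2,\qquad\tilde f=1-\cos\frac{\pi\chi(a)}2,\qquad\sigma_t=f\,e^{i\nu(\vt+t)},\qquad\tau=\frac{f\,e^{-i\nu\vt}}{1-e^{2\pi ir\nu}}.$$
These functions vanish for $|\vt|>\pi-\eta$. Extended by zero, they are symbols with norms at most $\eta^{-C}$. Moreover $\partial_t\sigma_t=\mathcal D\sigma_t$, and $\sigma_t(0,\vt)=-fe^{i\nu t}$ is even in $\vt$.

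\emph{Step 3. Equidistribution.} Let $X=\eta^{-C}(1+\ka\sqrt\delta)$, with $C$ large enough. By \eqref{heis} and Lemma \ref{calculus},
$$V^r\Op(\sigma_0)-\Op(\sigma_{2\pi r})V^r=O_1(X).$$
We multiply by $\Op(\tau)$, take the trace and use its cyclicity. Since $\tau(\sigma_0-\sigma_{2\pi r})=f^2$, after increasing $C$ we obtain
\begin{equation}\label{fourier}
|\tr(V^rF^*F)|\le X\qquad\text{for }1\le r\le1/\eta,\qquad\text{where }F=\Op(f).
\end{equation}
Consider the positive measure $\mu=\tr\big(F\,1_{(\cdot)}(\Theta)\,F^*\big)$ on $[0,2\pi)$. Its Fourier coefficients are bounded by \eqref{fourier}, and by Lemma \ref{calculus} its mass is $\ka+O(\eta\ka+X)$. The Erd\H os--Tur\'an inequality (see \cite[Chapter 1]{montgomery}) gives
$$\mu\big((\theta,2\pi)\big)=\ka\Big(1-\frac\theta{2\pi}\Big)+O\big(\eta\ka+X/\eta\big),$$
uniformly in $\theta$. Integrating in $\theta$,
$$\tr(\Theta F^*F)=\int\theta\,d\mu=\pi\ka+O\big(\eta\ka+X/\eta\big).$$
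Finally, $f^2+(1-\tilde f)^2=1$. With $\tilde F=I-\Op(\tilde f)$, Lemma \ref{calculus} gives $F^*F+\tilde F^*\tilde F=I+O_1(X)$. Since $0\le\Theta\le2\pi$,
$$\tr\Theta\ge\tr(\Theta F^*F)-CX\ge\pi\ka-C\ka\Big(\eta+\eta^{-C}\big(\ka^{-1}+\sqrt\delta\big)\Big).$$
We choose for $\eta$ a small power of $\ka^{-1}+\sqrt\delta$ and apply Theorem \ref{thbaur}.
\end{proof}

\begin{cor}\label{corgeneral}
There are absolute constants $\delta_0,C,c>0$ such that every set $\Om\subset\R^2$ of finite positive measure with $\delta=\delta(\Om)<\delta_0$ satisfies
$$E_\Om(\ka)\le C\sqrt W\,\Big(\big(\delta+W^{-1}\big)^c+\delta\log(2+W)\Big),\qquad W=W_\Om(\ka).$$
\end{cor}
\begin{proof}
By scaling let $|\Om|=\pi$.

\emph{Step 1. Smooth bounded open sets.} The boundary consists of Jordan curves of lengths $P_0\ge P_1\ge\dots$, which enclose domains $G_i$. Let $\sigma_i=1$ if the $i^{th}$ curve is the outer boundary of a component of $\Om$, and $\sigma_i=-1$ if it bounds a hole. Applying \eqref{bracket} to each component together with its holes, we get
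$$|\Om|=\sum\sigma_i|G_i|,\qquad N_\Om\le\sum\sigma_iN_{G_i}.$$
By the isoperimetric inequality, $4\pi|\Om|\le\sum P_i^2\le P_0P(\Om)$. Hence $\sum_{i\ge1}P_i\le C\delta$ and $\sum_{i\ge1}|G_i|\le C\delta^2$. So $\sigma_0=1$, $|G_0|=\pi+O(\delta^2)$ and $\delta(G_0)\le C\delta$. The claim follows by applying Theorem \ref{thjordan} to $G_0$, the inequality $N\le W$ to the other $G_i$ with $\sigma_i=1$, and Lemma \ref{courant} to those with $\sigma_i=-1$.

\emph{Step 2. Approximation.} Let $f_n$ be the mollification of $1_\Om$ at scale $1/n$. For a suitable $t\in(1/4,1/2)$ and along a subsequence, the sets $\Om_n=\{f_n>t\}$ are smooth and bounded, and their areas and perimeters converge to those of $\Om$ (see the proof of \cite[Theorem 13.8]{maggi}).

Let $\zeta$ be a Lipschitz function equal to $0$ on $[0,1/2]$ and to $1$ on $[3/4,1]$. If $u\in H^1(\R^2)$ vanishes a.e.\ outside $\Om$, then $\zeta(f_n)u\in H^1_0(\Om_n)$. These functions converge to $u$ in $H^1$, provided that
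$$n^2\int_{\{f_n<3/4\}}u^2\to0.$$
If $f_n(x)<3/4$, then the complement of $\Om$ fills a fixed fraction of $B_{1/n}(x)$, and on this ball Poincar\'e's inequality gives $n^2\int u^2\le C\int|\nabla u|^2$. We cover $\{f_n<3/4\}$ by such balls, with bounded overlap. A point where $\Om$ has density one lies in their union for only finitely many $n$, so the limit is zero by dominated convergence.

It follows that $\limsup_n\lambda_j(\Om_n)\le\lambda_j(\Om)$ for every $j$. We apply Step 1 to $\Om_n$ at a frequency $\ka'>\ka$, and let first $n\to\infty$ and then $\ka'\to\ka$.
\end{proof}

\section{Optimal sets under area and perimeter constraints}\label{optimal}

\begin{teo}\label{thmain}
There is an absolute constant $C$ such that the following holds for every sufficiently large $k$. If $\Om_k^*$ is a solution of \eqref{pbconv} or of \eqref{pbfree}, then
$$\delta(\Om_k^*)\ge(\log k)^{-C}.$$
If $\Om_k^*$ solves \eqref{pbconv}, then also $|\Om_k^*\triangle B|\ge(\log k)^{-C}$ for every disc $B$ of unit area.
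\end{teo}
\begin{proof}
Write $\Om=\Om_k^*$ and $\delta=\delta(\Om)$, and choose $\ka$ so that $W_\Om(\ka)=k+\sqrt k-\gamma_k$. In both cases $\lambda_k(\Om)\le\lambda_k^*$, so Theorem \ref{thvalue} gives $N_\Om(\ka)\ge k$. Since $W_\Om(\ka)\ge k$, we get $E_\Om(\ka)\ge\gamma_k$. By Corollary \ref{corgeneral}, either $\delta\ge\delta_0$ or
$$(\log k)^{-25}\le C\big((\delta+k^{-1})^c+\delta\log k\big).$$
This proves the first claim.

Now let $\Om$ be convex, take $B$ centred at the origin, and suppose that $\eta=|\Om\triangle B|$ is small. Then $\Om$ contains $B/2$. If $\Om$ has a point at distance $t\le1$ from $B$, it contains a triangle of area $ct^2$ outside $B$. Hence $\Om\subset(1+C\sqrt\eta)B$. The perimeter is monotone on convex sets, so $\delta\le C\sqrt\eta$, and the second claim follows from the first.
\end{proof}

\begin{oss}
Optimality enters only through the inequality $\lambda_k(\Om)\le\lambda_k^*$. The bound on the deficit therefore holds for the minimizers in any class of sets that contains the convex ones, for instance the simply connected sets. We have not tried to optimize the exponent $25$. On the other hand, Theorem \ref{thjordan} shows that convex sets converging to the disc can improve on \eqref{disc} only by $o(\sqrt k)$. For such competitors, \eqref{res1} is thus sharp up to the logarithmic factor.
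\end{oss}

Under a perimeter constraint, a deficit $\delta$ costs $\delta k$ instead of $\delta\sqrt k$, and the outcome is the opposite one. The problem
\begin{equation}\label{pbper}
\min\big\{\lambda_k(\Om)\,:\,\Om\subset\R^2\ \text{open},\ |\Om|<\infty,\ \mathcal H^1(\partial\Om)=2\pi\big\}
\end{equation}
has convex solutions \cite{vdbi}, which converge to the unit disc \cite{bf}.

\begin{prop}
There is $c>0$ such that the convex solutions $\Om_k$ of \eqref{pbper} satisfy
$$\lambda_k(\Om_k)=4k+4\sqrt k+O(k^{1/2-c}),\qquad\delta(\Om_k)=O(k^{-1/2-c}).$$
\end{prop}
\begin{proof}
Let $\delta=\delta(\Om_k)$, $\ka^2=\lambda_k(\Om_k)$ and $W=W_{\Om_k}(\ka)$. Comparing with the unit disc and using \eqref{disc} and Theorem \ref{thbaur}, we find
$$(1+\delta)W=\frac{\ka^2}4\le k+\sqrt k+Ck^{1/3},\qquad k\le N_{\Om_k}(\ka)\le W.$$
Hence $\delta\le Ck^{-1/2}$. Theorem \ref{thjordan} now gives $k\le W-\sqrt W+Ck^{1/2-c}$, and so $W\ge k+\sqrt k-Ck^{1/2-c}$. Both claims follow by comparing this with the upper bound for $(1+\delta)W$.
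\end{proof}

\appendix
\section{Appendix: Proof of Lemma \ref{calculus}}
We may assume $|\sigma|_6=|\tau|_6=1$. Then $|\partial_x^i\sigma_j|\le C\langle j\rangle^{i-6}$ for $i=0,1,2$, where $\langle j\rangle=1+|j|$, and the same holds for $\tau$. The trace norm of a matrix is at most the sum of the moduli of its entries. In particular, the Hankel part of $\Op(\sigma)$ is $O_1(1)$. In (a) and (b) we may therefore replace $\Op(\sigma)$ by the matrix $T(\sigma)_{nm}=\sigma_{n-m}(m/\ka)$, whose columns vanish for $m\ge2\ka$.

\emph{Proof of (a).} The matrix $T(\sigma)$ has finite rank, and its norm is bounded by Schur's test. Its trace is the Riemann sum $\sum_m\sigma_0(m/\ka)$.

\emph{Proof of (b).} We have
$$\big(T(\sigma)T(\tau)\big)_{nm}=\sum_{l\ge1}\sigma_{n-l}(l/\ka)\,\tau_{l-m}(m/\ka).$$
If we replace $l/\ka$ by $m/\ka$ and then add the terms with $l\le0$, we obtain $T(\sigma\tau)_{nm}$. Summed over $n$ and $m$, the two errors are bounded by
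$$\frac C\ka\sum_{m\le2\ka}\sum_{n,l}\langle n-l\rangle^{-5}\langle l-m\rangle^{-5}\le C\qquad\text{and}\qquad C\sum_{m\ge1}\sum_{l\le0}\langle l-m\rangle^{-6}\le C.$$
The entries of $T(\sigma)^*-T(\overline\sigma)$ are $(\overline\sigma)_{n-m}(n/\ka)-(\overline\sigma)_{n-m}(m/\ka)$. They are $O(\ka^{-1}\langle n-m\rangle^{-4})$ and vanish unless $\min(n,m)\le2\ka$, so their sum is bounded. For $n\ge2$, the entries of $[S,T(\sigma)]$ are $\sigma_{n-m-1}(m/\ka)-\sigma_{n-m-1}((m+1)/\ka)$ and are treated in the same way. Those of the first row are $O(m^{-6})$. The commutator with $S^*$ is estimated by taking adjoints.

\emph{Proof of (c).} Define $A_{nm}=\sigma_{n-m}(m/\ka)-\sigma_{n+m}(0)$ for all $n,m\ge0$. Then $A_{n0}=0$. Since $\sigma_{-m}(0)=\sigma_m(0)$, we also have $|A_{0m}|\le C\ka^{-1}m^{-4}$. Hence, up to $O_1(1)$, the entries of $[J,\Op(\sigma)]$ are
$$\frac\ka2\big(A_{n+1,m}+A_{n-1,m}-A_{n,m+1}-A_{n,m-1}\big)-(n-m)A_{nm},\qquad n,m\ge1.$$
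The Hankel part cancels in the first bracket, and it contributes $O_1(1)$ to the last term. With $j=n-m$ and $x=m/\ka$, what remains is
\begin{multline*}
\frac\ka2\Big(\sigma_{j+1}(x)-\sigma_{j+1}(x-\ka^{-1})+\sigma_{j-1}(x)-\sigma_{j-1}(x+\ka^{-1})\Big)-j\sigma_j(x)\\
=\tfrac12\big(\sigma_{j+1}'(x)-\sigma_{j-1}'(x)\big)-j\sigma_j(x)+O\big(\ka^{-1}\langle j\rangle^{-4}\big).
\end{multline*}
The main term is $i(\mathcal D\sigma)_j(x)$. The error vanishes for $m>2\ka+1$, so it is $O_1(1)$, and so is the Hankel part of $\Op(\mathcal D\sigma)$.\qed

\end{document}
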